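\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\newtheorem{nota}[teo]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\title{Integrable algebraic twist maps\\ are algebraically integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the local integrability of planar measure preserving maps given by algebraic, possibly multivalued, functions. If a punctured neighborhood of an elliptic twist point is filled by invariant curves, or merely contains no isolated periodic orbit, then the map has an algebraic first integral. Moreover, it is algebraically conjugate to a birational map that preserves a rational or elliptic fibration. The same conclusion holds on any twist annulus filled by invariant graphs. As consequences, local integrability is a global property, and the iterates of an integrable map have a bounded number of branches. We apply the result to a class of irrational difference equations that includes the implicit midpoint rule.
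\end{abstract}

\section{Introduction and main results}

The integrability of a planar map can be understood in two ways. In dynamics it means that an open set is filled by invariant curves. In the theory of difference equations it usually means that there is a rational or algebraic first integral. Each notion has its own obstructions. Cima, Gasull and Ma\~nosa \cite{CGM}, developing an idea of G.~Lowther, exclude smooth first integrals near an elliptic point when there are finitely many $N$-periodic points for an unbounded set of periods $N$. Rychlik and Torgerson \cite{RT} proved that the Cohen map $(x,y)\mapsto(y,-x+\sqrt{y^2+1})$ has no algebraic first integral. They also discussed the possibility that their theorem leaves open: an analytic first integral with a dense set of algebraic level curves and a dense set of transcendental ones. Our main result, Theorem~\ref{T-main} below, shows that under a twist condition this never happens for an algebraic map, and that the two notions of integrability coincide.

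A real analytic diffeomorphism $F$ between connected open subsets of $\R^2$ is \emph{algebraic} if its components are algebraic over $K=\C(x,y)$. It is \emph{measure preserving} if it preserves a real analytic area form. An elliptic fixed point $p$ of such a map, with eigenvalues $\lambda,\bar\lambda$, is a \emph{twist point} if its first non-vanishing Birkhoff constant is $B_n$, for some $n\ge1$, and $\lambda^\ell\ne1$ for $1\le\ell\le2n+2$. In that case there are analytic coordinates in which the area form is constant and
\begin{equation}\label{E-NF}
F(z)=\lambda z\,e^{ib|z|^{2n}}+O(|z|^{2n+2}),\qquad b\in\R\setminus\{0\}.
\end{equation}
We say that $F$ is \emph{$\mathcal C^0$-locally integrable} at $p$ if $p$ has arbitrarily small punctured neighborhoods that are unions of pairwise disjoint invariant Jordan curves surrounding $p$. This is implied by the $\mathcal C^m$-local integrability of \cite{CGM}. A periodic orbit is \emph{isolated} if, for some $N$, its points are isolated fixed points of $F^N$.

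On a connected invariant open set, or in the field of meromorphic germs at a fixed point, let $K_F$ be the field generated over $\C$ by the components of all the iterates $F^n$, $n\in\Z$. It is algebraic over $K$, and $\sigma a=a\circ F$ is an automorphism of it. We say that $F$ is \emph{algebraically integrable} if $K_F$ contains a finitely generated subfield $M_\infty$ of transcendence degree two such that
\[
\sigma M_\infty=M_\infty,\qquad\text{and}\qquad \sigma H=H\ \text{ for some non-constant }H\in M_\infty .
\]
Geometrically, a finite-to-finite algebraic change of variables turns $F$ into a birational map of a projective surface with a rational first integral $H$. If $F$ is not periodic, this map has infinite order on the generic level set of $H$, whose components are therefore rational or elliptic curves.

\begin{teo}\label{T-main}
Let $p$ be a twist point of an algebraic measure preserving map $F$. The following statements are equivalent:
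\begin{itemize}
\item[(a)] $F$ is $\mathcal C^0$-locally integrable at $p$.
\item[(b)] Some neighborhood of $p$ contains no isolated periodic orbit other than $p$.
\item[(c)] $F$ has a non-constant first integral that is meromorphic near $p$ and algebraic over $K$.
\item[(d)] $F$ is algebraically integrable at $p$.
\end{itemize}
\end{teo}

Thus isolated periodic orbits, which underlie the criterion of \cite{CGM}, are the only obstruction to integrability. In particular, the results of \cite{CGM} and \cite{RT} on the Cohen map detect the same phenomenon. The fixed point is not essential. Set $\T=\R/\Z$.

\begin{teo}\label{T-annulus}
Let $F$ be an algebraic measure preserving map of an open annulus $\mathcal A$. Assume that $\mathcal A$ has analytic coordinates $(\theta,r)\in\T\times\R$ in which $F(\theta,r)=(\theta',r')$ satisfies $\partial\theta'/\partial r\ne0$. If $\mathcal A$ is a union of pairwise disjoint invariant Lipschitz graphs $r=\psi(\theta)$, then $F$ is algebraically integrable.
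\end{teo}

Both theorems rest on the next one, where neither the invariant measure nor the conjugacy is assumed to be algebraic.

\begin{teo}\label{T-core}
Let $J$ be an open interval and let $\Phi$ be a real analytic diffeomorphism from $J\times\T$ onto an annulus of $\R^2$. If the map $F$ defined by
\[
F(\Phi(w,t))=\Phi(w,t+w)
\]
is algebraic, then it is algebraically integrable.
\end{teo}

For birational maps, Theorem~\ref{T-core} follows from Cantat's theorem that infinitely many totally invariant curves force a rational first integral. Bell, Moosa and Topaz \cite{BMT} extended that theorem to correspondences, again for totally invariant curves. It does not apply here, because a curve of periodic points is only known to be invariant under one branch of $F$. To our knowledge Theorem~\ref{T-core} is new for multivalued maps, and this is the main contribution of the paper. A much sharper rigidity is known for one particular family, the convex billiards, by the recent solution of the near-boundary Birkhoff conjecture \cite{O}. We do not use it.

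The proof has three ingredients. The first is a theorem of Chatzidakis and Hrushovski \cite{CH}, which originates in the work of Willis \cite{W} on tidy subgroups. It gives coordinates in which each point of an orbit is a rational function of any earlier point and any later point. The second is an analytic continuation along the periodic circles, which shows that in these coordinates the circles are parametrized by elliptic or trigonometric functions. The third is to close up the neighboring complex curves, and in the trigonometric case this requires a valuation-theoretic argument. To pass from Theorem~\ref{T-core} to Theorems~\ref{T-main} and~\ref{T-annulus} we construct analytic action-angle coordinates, by a Newton scheme in the spirit of R\"ussmann \cite{Ru} and Ito \cite{I}. Such coordinates are obtained in \cite{A} from a non-degenerate analytic first integral, and the passage from continuous to analytic foliations is carried out for billiards in \cite{O}.

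Our first application is that integrability on a small open set has global consequences.

\begin{corol}\label{C-global}
Let $F$ be an algebraic diffeomorphism of a connected open set $\U\subset\R^2$ onto itself. Assume that, on some part of $\U$, it satisfies the hypotheses of Theorem~\ref{T-annulus} or~\ref{T-core}, or those of Theorem~\ref{T-main} together with (a). Then:
\begin{itemize}
\item[(i)] $F$ has a non-constant algebraic first integral that is meromorphic on all of $\U$.
\item[(ii)] $F$ has no transversal homoclinic point in $\U$.
\item[(iii)] The number $[K\cdot\sigma^nK:K]$ of branches of the algebraic map $F^n$ is bounded for $n\in\Z$.
\end{itemize}
\end{corol}

Item (iii) is a rigorous form of Veselov's suggestion \cite{V} that integrable multivalued maps have few images. It also complements \cite{HRZ}, where algebraic entropy is defined under the assumption that all the iterates lie in one finite extension of $K$. In the coordinates given by $M_\infty$, an integrable map is even birational.

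The second application is a version, for branch points, of the singularity confinement test of \cite{GRP}. It needs no information on periodic orbits, and no hypothesis on the poles of the equation.

\begin{teo}\label{T-standard}
Let $F(x,y)=(y,-x+f(y))$, with $f$ algebraic. Assume that some branch of $f$ is ramified and finite at a point of $\C$. Assume also that all the branches of $f$ at infinity satisfy $f(y)/y\to\kappa$, for one number $\kappa\notin\{2\cos\pi s: s\in\Q,\ 0<s<1\}$. Then $F$ is not algebraically integrable. Hence it is not $\mathcal C^0$-locally integrable at any twist point, and no twist annulus is filled by invariant Lipschitz graphs.
\end{teo}

\begin{corol}\label{C-midpoint}
The conclusions of Theorem~\ref{T-standard} hold for the implicit midpoint rule applied to $\ddot q=-V'(q)$, for every real polynomial $V$ of degree at least three and every non-zero step size.
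\end{corol}

Section~\ref{S-prel} collects the preliminary results. Theorem~\ref{T-core} is proved in Section~\ref{S-core}, and Theorems~\ref{T-main} and~\ref{T-annulus} in Section~\ref{S-main}. Section~\ref{S-appl} contains the applications and an example showing that the twist condition cannot be dropped.

\section{Preliminary results}\label{S-prel}

\subsection{A choice of algebraic coordinates}

\begin{teo}[{\cite[Thm.~1.8]{CH}}]\label{T-CH}
Let $\sigma$ be a $\C$-automorphism of a field extension of $\C$, and let $a$ be a finite tuple such that $\sigma a$ is algebraic over $\C(a)$. Then there is a finite tuple $c$ in $\C(a,\sigma a,\sigma^2a,\ldots)$ such that $a$ is algebraic over $\C(c)$ and $\sigma^ic\in\C(c,\sigma^\ell c)$ whenever $0<i<\ell$.
\end{teo}

We apply it to $a=(x,y)$ in $K_F$. The field $M=\C(c)$ has transcendence degree two, and
\begin{equation}\label{E-tidy}
M\subset\sigma^{-i}M\cdot\sigma^{j}M\qquad\text{for all }i,j\ge1.
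\end{equation}

\subsection{Two extension lemmas}

Both lemmas are variations on classical theorems of Hartogs type.

\begin{lem}\label{L-Bernstein}
Let $g(\e,t)$ be holomorphic near $(0,0)$, and let $r,L,N>0$. Assume that, for every real $s$ with $|s|\le L/r$, the germ $\e\mapsto g(\e,s\e)$ extends holomorphically to $|\e|<r$ with modulus at most $N$. Then $g$ extends holomorphically to $|\e|/r+2|t|/L<1$.
\end{lem}

\begin{proof}
Let $g=\sum g_n$ be the expansion in homogeneous polynomials. Cauchy's estimate gives $|g_n(1,s)|\le Nr^{-n}$ on $[-L/r,L/r]$. By Bernstein's inequality for the growth of a polynomial off an interval, $|g_n(1,s)|\le Nr^{-n}(1+2r|s|/L)^n$ for all $s\in\C$. Hence $|g_n(\e,t)|\le N(|\e|/r+2|t|/L)^n$.
\end{proof}

\begin{lem}\label{L-Levi}
Let $g(\e,t)$ be meromorphic near $(0,0)$. If for every small real $\e>0$ it extends meromorphically to a neighborhood of $\{\e\}\times\{|t|<\rho\}$, then the same is true for $\e=0$.
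\end{lem}

\begin{proof}
Let $\rho(\e)$ be the largest radius for which such an extension exists. By the Hartogs--Levi theorem, $-\log\rho(\e)$ is subharmonic or identically $-\infty$, see \cite[Ch.~1]{Siu}. A segment is not thin at its endpoint \cite[Thm.~3.8.3]{Ran}, so $\rho(0)=\liminf_{\e\to0^+}\rho(\e)\ge\rho$.
\end{proof}

\subsection{Periodic arcs through a fixed point}

\begin{lem}\label{L-arcs}
Let $G:(\C^2,0)\to(\C^2,0)$ be a holomorphic germ, not necessarily invertible. There is $m\ge1$, depending only on the eigenvalues of $DG(0)$, with the following property. If $\gamma:(\C,0)\to(\C^2,0)$ is holomorphic, $\zeta$ is a root of unity and $G(\gamma(z))=\gamma(\zeta z)$, then $\gamma(\zeta^mz)=\gamma(z)$.
\end{lem}

\begin{proof}
Let $\Gamma\subset\C^*$ be the group generated by the non-zero eigenvalues of $DG(0)$, and let $m$ be the order of its torsion subgroup. Let $(\mathcal O,\mathfrak m)$ be the local ring of $(\C^2,0)$. The substitution $z\mapsto\zeta z$ acts with finite order on $\gamma^*\mathcal O$, so this space is spanned by eigenvectors. Each eigenvector survives in $\gamma^*\mathcal O/\gamma^*\mathfrak m^N$ for $N$ large. Its eigenvalue is therefore an eigenvalue of $G^*$ on $\mathcal O/\mathfrak m^N$, and so it is a root of unity in $\Gamma$. Thus $z\mapsto\zeta^mz$ acts trivially on $\gamma^*\mathcal O$.
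\end{proof}

\section{Proof of Theorem \ref{T-core}}\label{S-core}

We identify the annulus with $J\times\T$, so that $\sigma a(w,t)=a(w,t+w)$, and we take $c$ and $M$ as in \eqref{E-tidy}. The elements of $K_F$ are quotients of analytic functions. Hence, for $w$ in a compact interval, a non-zero element has a well defined non-zero restriction to all but finitely many circles $\{w\}\times\T$. An element fixed by some $\sigma^m$, $m\ge1$, depends only on $w$. In particular $\sigma^mc\ne c$.

We call $w_0\in J$ \emph{good} if it is rational and $c$ is analytic and of rank two at some point of $\{w_0\}\times\T$. In a compact interval all but finitely many rationals are good. Given a good $w_0$ with denominator $q$, we use the variable $\e=q(w-w_0)$. Then $\sigma^q$ is the composition with the shear
\[
R(\e,t)=(\e,t+\e).
\]

\subsection{Continuation along a periodic circle}

\begin{propo}\label{P-cont}
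If $w_0$ is good, then $c$ extends meromorphically to a neighborhood of $\{\e=0\}\times\C$. The function $c(0,\cdot)$ is either elliptic or rational in $z=e^{2\pi it}$.
\end{propo}

\begin{proof}
\emph{Step 1: a differential equation.} Choose $u,v\in M$ that are local coordinates at a general point of the circle $\e=0$, with $\partial_tu\ne0$. Normalizing, compactifying and desingularizing the surface parametrized by $(u,v,c,\sigma^qc)$, we get a smooth projective surface $Y$ with function field $M\cdot\sigma^qM$. The natural meromorphic map $\Psi(\e,t)$ into $Y$ is a local biholomorphism at the general point of the circle. The image of the circle satisfies $\sigma^qc=c$, so it lies in an irreducible algebraic curve $C\subset Y$. Replacing $v$ by a polynomial in $u,v$, we may assume that $v$ is a local equation of $C$ at its general point.

Let $\bar C$ be the normalization of $C$. Outside a finite set $\Sigma\subset\bar C$, the pair $(u,v)$ is a system of coordinates on $Y$, the curve $C$ is given by $v=0$, and $c$, $\sigma^qc$, $\sigma^qu$, $\sigma^qv$ are regular. There, the formula $(u,v)\circ G=(\sigma^qu,\sigma^qv)$ defines a local map $G$ that fixes $C$ pointwise and satisfies $G\circ\Psi=\Psi\circ R$. Write $v(\e,t)=\e b(t)+O(\e^2)$. Expanding $u(\e,t+\e)$ and $v(\e,t+\e)$ in powers of $\e$, we find
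\[
G(u,v)=\big(u+\alpha v+O(v^2),\ v+\beta v^2+O(v^3)\big),
\]
where $\alpha\not\equiv0$ and $\beta$ are rational functions on $C$. We also find that, along $\e=0$,
\begin{equation}\label{E-ode}
u'=\alpha b,\qquad b'=\beta b^2 .
\end{equation}
We add the zeros of $\alpha$ to $\Sigma$. Eliminating $b$ gives $u''=\alpha^{-1}(d\alpha/du+\beta)(u')^2$. Consequently, near each point of $\bar C\setminus\Sigma$ there is a coordinate $\tau$ in which the solutions of \eqref{E-ode} are affine functions of $t$.

Let $S\supset\R$ be the largest open horizontal strip such that $c$ is meromorphic near $\{0\}\times S$. Then $\Psi$ is meromorphic there too, and $P=\Psi(0,\cdot):S\to\bar C$ is holomorphic, non-constant and $1$-periodic. Suppose that $S$ has a finite upper edge $\im t=h$. Steps 2--4 lead to a contradiction, and the lower edge is treated in the same way.

\smallskip
\emph{Step 2: $P$ extends holomorphically through some point $t_0$ of the edge, with $P(t_0)\notin\Sigma$.} Assume that it does not. Suppose first that $\im t_j\to h$ and $P(t_j)\to P_*\notin\Sigma$. Let $\Delta$ be a disc centered at $P_*$ in the coordinate $\tau$. Near $t_j$, the function $\tau\circ P$ is an affine map $A_j$, so $\tau^{-1}\circ A_j$ extends $P$ to the disc $\Delta_j=A_j^{-1}(\Delta)$. By assumption $\Delta_j$ does not meet the edge. Hence its radius tends to zero, and $\Delta_j\subset S$ for large $j$.

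Fix one such index $i$ and write $A_j^{-1}A_i(t)=a_jt+b_j$, so that $a_j\to0$. The function $P((t-b_j)/a_j)$ is defined on the strip $a_jS+b_j$ and has period $a_j$. It equals $P$ on $\Delta_j$, and hence on the intersection of the two strips, which is convex. If $a_j\notin\R$, it extends $P$ across the edge, contrary to our assumption. If $a_j\in\R$, then $a_j$ is a period of $P$, which is impossible for large $j$.

Therefore $P(t)$ tends to $\Sigma$ as $\im t\to h$, and by connectedness it tends to a single point. The reflection principle makes $P$ constant, a contradiction.

\smallskip
\emph{Step 3: $c$ extends holomorphically to a neighborhood of $(0,t_0)$.} Take $L>0$ so small that $P$ maps the disc $|t-t_0|\le3L$ into a chart $(u,v)$ of $Y$ that avoids $\Sigma$. Choose $t_1\in S$, with $|t_1-t_0|<L/2$, such that $\Psi$ is holomorphic at $(0,t_1)$. In the variables $(u,b)$, where $b=v/\e$, the maps $G^{\pm1}$ read
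\[
(u,b)\mapsto(u,b)\pm\e(\alpha b,\beta b^2)+O(\e^2).
\]
This is Euler's scheme, with complex step $\pm\e$, for the system \eqref{E-ode}, whose solution exists on the whole disc. By the usual error estimate there is $r\in(0,L/2)$ such that the points $G^k\Psi(\e,t_1+s\e)$ are defined and stay in the chart whenever $|\e|<r$, $0\le s<1$ and $|k\e|\le2L$. For small $\e$ these points equal $\Psi(\e,t_1+(k+s)\e)$. Lemma~\ref{L-Bernstein} then extends $\Psi$ holomorphically to a neighborhood of $\{0\}\times\{|t-t_1|<L/2\}$. Since $c$ is regular at $P(t_0)$, the claim follows.

\smallskip
\emph{Step 4: $c$ extends across the whole edge.} By periodicity, there are $r>0$ and $0<\delta<h$ such that, for $|\e|<r$, the function $c$ is meromorphic on the union of the strip $0\le\im t\le h-\delta/16$ and the discs $D_k=\{|t-t_0-k|<\delta\}$, $k\in\Z$. Let $t_2$ be a point of the edge, and let $0<\e_1<\min(r,\delta/4)$ be real. Choose integers $i,j\ge1$ such that $t_2-i\e_1$ and $t_2+j\e_1$ are within $\delta/4$ of the centers of two of the discs $D_k$. By \eqref{E-tidy}, there is a rational map $Q$ such that
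\[
c(\e,t)=Q\big(c(\e,t-i\e),\,c(\e,t+j\e)\big).
\]
For $\e$ near $\e_1$, this identity holds on $0\le\im t<h-\delta/8$, and its right-hand side is meromorphic on $|t-t_2|<\delta/2$. So the hypothesis of Lemma~\ref{L-Levi} holds for the disc of center $t_2-\sqrt{-1}\,\delta/6$ and radius $\delta/4$, and $c$ extends to a neighborhood of $(0,t_2)$. The edge is compact modulo $\Z$, so this contradicts the maximality of $S$. Thus $S=\C$.

\smallskip
\emph{Step 5: the function $P$.} Let $\Lambda$ be the group of affine maps $A$ of $\C$ with $P\circ A=P$. By Step 1, it acts transitively on each fiber of $P$ over $\bar C\setminus\Sigma$. Its translations form a discrete group $\Lambda_0\ni1$. The linear parts of the elements of $\Lambda$ preserve $\Lambda_0$, so $\Lambda_0$ has finite index in $\Lambda$. If $\Lambda_0$ has rank two, $P$ is elliptic. Otherwise $P$, as a function of $z\in\C^*$, has finite fibers over $\bar C\setminus\Sigma$, and it extends to $\PP^1$ by Picard's theorem.
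\end{proof}

\subsection{The elliptic case}

\begin{lem}\label{L-elliptic}
Assume that $w_0$ is good and that $P$ is elliptic. Then, for $\e$ in a small disc $D$, there is a holomorphic function $\varpi(\e)\notin\R$ such that $c$ is meromorphic on $D\times\C$ with periods $1$ and $\varpi(\e)$ in $t$.
\end{lem}

\begin{proof}
Let $\varpi_0\notin\R$ be a period of $P$. For general $t_1$, the maps $\Psi(\e,t)$ and $\Psi(\e,t+\varpi_0)$ are local biholomorphisms at $(0,t_1)$, because $b=u'/\alpha\ne0$. They agree on $\e=0$, and both conjugate $R$ to $G$. Hence $\Psi(\e,t+\varpi_0)=\Psi(\Theta(\e,t))$, where the germ $\Theta$ commutes with $R$ and is the identity on $\e=0$.

A holomorphic germ invariant under $R$ depends only on $\e$, as one sees from the first non-constant coefficient of its expansion in $\e$. It follows that
\[
\Theta(\e,t)=\big(\e k(\e),\ k(\e)t+l(\e)\big),\qquad k(0)=1,\quad l(0)=0 .
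\]
The identity $c(\e,t+\varpi_0)=c(\Theta(\e,t))$ continues along $\{0\}\times\C$. Replacing $t$ by $t+1$, we see that $u(\e k(\e),\cdot)$ is invariant, near $t_1$, under the small translation by $k(\e)-1$. Since $\partial_tu(0,t_1)\ne0$, we get $k\equiv1$. So $\varpi=\varpi_0-l$ is a period. For small $\e$ the function $c$ is meromorphic on a neighborhood of a period parallelogram, and it extends to $D\times\C$ by periodicity.
\end{proof}

\subsection{The rational case}

The next lemma compares infinitely many periodic circles, in order to find one along which the family of curves does not degenerate.

\begin{lem}\label{L-rational}
Assume that $c(w,\cdot)$ is rational in $z$ for every good $w$. Then, for some good $w_0$, the function $c(w,z)$ is meromorphic on a neighborhood of $\{w_0\}\times\PP^1$.
\end{lem}

\begin{proof}
Fix a non-principal ultrafilter on the set of good values in a compact subinterval of $J$. ``Almost all $w$'' refers to it. By Proposition~\ref{P-cont}, it suffices to prove that $c$ extends to a neighborhood of $(w_0,0)$ for almost all $w_0$, since the same argument applies at $z=\infty$.

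Put $L=M\cdot\sigma M$ and $\zeta_w=e^{2\pi iw}$. Each $a\in L$ restricts, for almost all $w$, to a rational function $a_w(z)$, and $(\sigma a)_w(z)=a_w(\zeta_wz)$ if $a\in M$. The class of $(\operatorname{ord}_{z=0}a_w)_w$ in the ultrapower of $\Z$ defines a valuation $\nu$ on $L$. For $a\in M$ we have
\begin{equation}\label{E-val}
\nu(\sigma a)=\nu(a),\qquad\text{and}\qquad\nu(\sigma a-a)>0\ \text{ if }\nu(a)\ge0 .
\end{equation}
In particular $\nu$ is not trivial on $L$, nor on $M$. So either its residue field is $\C$ and its rational rank is one or two, or it is divisorial.

On a smooth projective model $Y$ of $L$, the natural map $\Psi(w,z)$ gives arcs $\gamma_w=\Psi(w,\cdot)$. For almost all $w$, the point $\gamma_w(0)$ lies in the center of $\nu$, and $\gamma_w$ is not contained in a prescribed curve. Since $\sigma^mc\ne c$,
\begin{equation}\label{E-nom}
\text{there is no $m\ge1$ such that $\gamma_w(\zeta_w^mz)=\gamma_w(z)$ for almost all $w$.}
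\end{equation}

Suppose first that the residue field is $\C$. Take algebraically independent $u,v\in M$ with $\nu(u)>0$. If the rational rank is two, take them with $\Q$-independent values. Choose $Y$ so that the divisors of $u$, $v$, $\sigma u$, $\sigma v$, $du\wedge dv$ and $d\sigma u\wedge d\sigma v$ are supported on a curve $Z$ with simple normal crossings. The center of $\nu$ is a point $y\in Z$.

\smallskip
\emph{Case 1: rational rank two.} Here $y$ is a crossing of $Z$, and the local equations $s,r$ of the two branches have independent values. By \eqref{E-val}, $\sigma u/u$ and $\sigma v/v$ are units at $y$. After multiplying $s$ and $r$ by analytic units, $(u,v)$ is a monomial map in $(s,r)$ with non-singular matrix. Extracting roots of units, we obtain finitely many germs $G=(s\cdot\text{unit},\,r\cdot\text{unit})$ with $(u,v)\circ G=(\sigma u,\sigma v)$. They differ by the diagonal maps that preserve $(u,v)$. For almost all $w$, one of them satisfies $G(\gamma_w(z))=\gamma_w(\zeta_wz)$. By Lemma~\ref{L-arcs}, this contradicts \eqref{E-nom}.

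\smallskip
\emph{Case 2: rational rank one.} At a crossing, the values of the two local equations are commensurable. By Euclid's algorithm, after finitely many blow-ups the center $y$ lies on only one component $\{s=0\}$ of the total transform of $Z$. We may take $u=s^e$, with $e\ge1$. The hypothesis on $du\wedge dv$ says that the derivative of $v$, with $s$ fixed, is $s^k$ times a unit, for some $k\in\Z$. So there are coordinates $(s,r)$ at $y$ such that
\[
u=s^e,\qquad v=A(s)+s^kr,
\]
with $A$ meromorphic. By \eqref{E-val}, $\sigma u$ is $s^e$ times a unit. In the same way, for each of the $e$ roots $\tilde s$ of $\sigma u$, there are coordinates $(\tilde s,\tilde r)$ at $y$ such that
\[
\sigma u=\tilde s^{\,e},\qquad\sigma v=\tilde A(\tilde s)+\tilde s^{\,\tilde k}\tilde r .
\]
Given $w$, choose the root for which $\tilde s(\gamma_w(z))=s(\gamma_w(\zeta_wz))$. Suppose that $\tilde k\ge k$, and put $B(s)=s^{-k}(\tilde A(s)-A(s))$. Then
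\[
r(\gamma_w(\zeta_wz))=\big(B(\tilde s)+\tilde s^{\,\tilde k-k}\tilde r\big)(\gamma_w(z)).
\]
Letting $z\to0$ shows that $B$ is holomorphic and that $B(0)=0$. Hence $G=(\tilde s,\,B(\tilde s)+\tilde s^{\,\tilde k-k}\tilde r)$, read in the coordinates $(s,r)$, is a holomorphic germ with $G(\gamma_w(z))=\gamma_w(\zeta_wz)$. If $\tilde k<k$, we exchange the two systems of coordinates and get a germ with $G(\gamma_w(\zeta_wz))=\gamma_w(z)$. Only finitely many germs arise, and again Lemma~\ref{L-arcs} contradicts \eqref{E-nom}.

\smallskip
\emph{Case 3: $\nu$ is divisorial.} This is the only remaining case. Choose $Y$ so that the center of $\nu$ is a curve $E$. Take $u,v\in M$ such that $u$ vanishes on $E$, to some order $e$, and $v|_E$ is non-constant. For almost all $w$, the point $y_w=\gamma_w(0)\in E$ avoids any prescribed finite set. Thus $s=u^{1/e}$ and $r=v-v(y_w)$ are coordinates at $y_w$. By \eqref{E-val},
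\[
G=\big((\sigma u)^{1/e},\,\sigma v-v(y_w)\big)=\big(\mu(r)s+O(s^2),\,r+O(s)\big),
\]
where $\mu^e$ is the rational function $(\sigma u/u)|_E$. For a suitable choice of the root, $G(\gamma_w(z))=\gamma_w(\zeta_wz)$, and so $\mu(0)$ is a power of $\zeta_w$. If $\mu^e$ were constant, Lemma~\ref{L-arcs} would contradict \eqref{E-nom}. Hence $\mu'(0)\ne0$ for almost all $w$. Let $w_0$ be such a value, with denominator $q$.

The first component of $G^q$ is $s(1+g)$, and $g|_E=\mu^q-1$ has a simple zero at $y_{w_0}$. We take $g$ as the new coordinate $r$. As $G^q$ fixes $\gamma_{w_0}$ pointwise, this arc lies in $\{r=0\}$, and $G^q$ fixes both axes pointwise. Off $E$ the map $(u,v)$ is locally injective, so by continuity $G(\Psi(w,z))=\Psi(w,e^{2\pi iw}z)$ near $(w_0,z)$, for small general $z\ne0$. Therefore
\begin{equation}\label{E-dil}
G^q(\Psi(\e,z))=\Psi(\e,e^{2\pi i\e}z).
\end{equation}
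Since $w_0$ is good, $\Psi$ has rank two at these points. So $DG^q$ is unipotent along $\{r=0\}$, and this forces
\[
G^q(s,r)=\big(s(1+r),\ r+O(sr^2)\big).
\]

Choose a small $\delta$ such that $\Psi$ is holomorphic near $\{0\}\times\{|z|=\delta\}$. The first component of \eqref{E-dil} gives there
\[
r(\e,z)=2\pi i\e\,(k+O(\delta))+O(\e^2),\qquad k=\operatorname{ord}_0(s\circ\gamma_{w_0})\ge1 .
\]
If $\e$ is small and $|\arg\e-\pi/2|<\pi/8$, it follows that $|\arg(-r)|<\pi/6$. Let $(s_n,r_n)$ be the forward $G^q$-orbit of such a point. As long as $|\arg(-r_n)|<\pi/3$ and $|r_n|\le2|r_0|$, we have $|s_{n+1}|\le|s_n|(1-|r_n|/4)$. Then $\sum|s_nr_n|\le4|s_0|$, and so $\log(r_n/r_0)=O(s_0)$. For small $\delta$ the two conditions therefore persist for all $n$, and the orbit stays in the chart.

For these values of $\e$, equation \eqref{E-dil} extends $\Psi(\e,\cdot)$ to a bounded holomorphic map on $0<|z|\le\delta$. The negative Laurent coefficients of $s(\e,\cdot)$ and $r(\e,\cdot)$ thus vanish for an open set of $\e$, and hence identically. So $\Psi$ is holomorphic, and $c$ is meromorphic, near $\{0\}\times\{|z|\le\delta\}$.
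\end{proof}

\subsection{The first integral and the birational model}

\begin{proof}[Proof of Theorem \ref{T-core}]
Let $\mathbf k$ be the field of germs of meromorphic functions of $w$ at $w_0$. By Proposition~\ref{P-cont} and Lemmas~\ref{L-elliptic} and~\ref{L-rational}, for a suitable $w_0$ the tuple $c$ belongs to a field $\mathbf K$ of the form $\mathbf k(\wp,\wp')$ or $\mathbf k(z)$. This is a function field of one variable over $\mathbf k$, and $\sigma$ is a $\mathbf k$-automorphism of it. Let $M_\infty\subset\mathbf K$ be the compositum of all the fields $\sigma^nM$. The fixed field of $\sigma$ in $M_\infty$ is $k_0=M_\infty\cap\mathbf k$.

The fields $M_\infty$ and $\mathbf k$ are linearly disjoint over $k_0$. Indeed, suppose that elements $f_i\in\mathbf k$, independent over $k_0$, satisfy a relation $\sum a_if_i=0$ with $a_i\in M_\infty$. Take it of minimal length and with $a_1=1$. Applying $\sigma$ and subtracting gives $\sigma a_i=a_i$ for all $i$, a contradiction.

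If $k_0=\C$, then $M\mathbf k$ has transcendence degree two over $\mathbf k$, which is impossible. So there is a non-constant $H\in M_\infty$ with $\sigma H=H$.

Moreover, $[M_\infty:Mk_0]\le[\mathbf K:M\mathbf k]<\infty$. Hence $M_\infty=M_Nk_0$ for some $N$, where $M_N$ is generated by the $\sigma^nc$ with $|n|\le N$. Adjoin to $M_N$ the finitely many elements of $k_0$ needed to express $\sigma^{\pm(N+1)}c$. The resulting field is stable under $\sigma^{\pm1}$, so it equals $M_\infty$. Thus $M_\infty$ is finitely generated.
\end{proof}

\section{Proofs of Theorems \ref{T-main} and \ref{T-annulus}}\label{S-main}

\subsection{Analytic action-angle coordinates}

Algebraicity plays no role in this subsection or in the next one. Write $A_\rho=\{(\theta,r)\in\C/\Z\times\C:|\im\theta|<\rho,\ |r|<\rho\}$.

\begin{propo}\label{P-Newton}
For each $\rho_0\in(0,1)$ there is $\epsilon_0>0$ with the following property. Let $0<\gamma\le1$, and let
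\[
\mathcal H=N(r)+\gamma h(\theta,r,\tau)
\]
be a real Hamiltonian, holomorphic on $A_{\rho_0}$, $1$-periodic in the time $\tau$, and continuous in $\tau$ except for jumps at the integers. Assume that $|N''/\gamma-1|\le1/10$ and $|h|\le\epsilon_0$. If the real time-one map of $\mathcal H$ has no isolated periodic orbit, then on some annulus it is analytically conjugate to $(w,t)\mapsto(w,t+w)$.
\end{propo}

\begin{proof}
We describe one step of an iteration. Assume that $|h|\le\epsilon$ and $|N''/\gamma-1|\le1/5$ on $A_\rho$, and put $\omega=N'$. Given $0<\delta<\rho/4$, let $m=\lceil\delta^{-1}\log(1/\epsilon)\rceil$. We write $X\lesssim Y$ for $|X|\le(m/\delta)^CY$, with $C$ an absolute constant, and we assume that $\epsilon$ is smaller than a large power of $\delta/m$. Expand $h=\sum h_k(r,\tau)e^{2\pi ik\theta}$.

\smallskip
\emph{The resonant coefficients are quadratically small.} Let $0<|k|\le m$ and $l\in\Z$. Since $\omega$ is real and injective, the equation $k\omega(r)+l=0$ has at most one solution $r_{kl}$ with $|r_{kl}|<\rho-\delta$, and it is real. When it exists, we claim that
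\begin{equation}\label{E-res}
c_{kl}:=\int_0^1h_k(r_{kl},\tau)e^{-2\pi il\tau}\,d\tau\ \lesssim\ \epsilon^2e^{-2\pi|k|(\rho-\delta)}.
\end{equation}

Write $-l/k=d/q$ in lowest terms, so that $q\le m$. Consider the solutions with initial data $|\im\theta|<\rho-\delta$ and $|r-r_{kl}|\le\epsilon^{1/2}$. They stay in $A_{\rho-\delta/2}$ for $0\le\tau\le q$, and
\[
r(\tau)-r\lesssim\gamma\epsilon,\qquad\theta(q)-\theta-d-q\big(\omega(r)-\omega(r_{kl})\big)\lesssim\gamma\epsilon .
\]
By Rouch\'e's theorem, the equation $\theta(q)=\theta+d$ has a unique solution $r=r_*(\theta)$ in this disc. The function $r_*$ is holomorphic, real and periodic, and $r_*-r_{kl}\lesssim\epsilon$. The time-$q$ map sends $(\theta,r_*(\theta))$ to $(\theta+d,\,r_*(\theta)+g(\theta))$, where
\[
g(\theta)+\gamma\int_0^q\partial_\theta h(\theta+\tau d/q,\,r_{kl},\tau)\,d\tau\lesssim\gamma\epsilon^2 .
\]
As the map is exact, $g$ has zero mean, and so it has a real zero. This zero gives a fixed point of the time-$q$ map, which by hypothesis is not isolated. The nearby fixed points lie on the graph of $r_*$, and hence $g\equiv0$. The $k$-th Fourier coefficient of the last integral is $2\pi ikq\,c_{kl}$, and \eqref{E-res} follows.

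\smallskip
\emph{The linearized equation.} Put
\[
\bar h=\int_0^1h_0\,d\tau,\qquad\varrho=\sum c_{kl}e^{2\pi i(k\theta+l\tau)},\qquad f=\sum_{|k|\le m}h_ke^{2\pi ik\theta}-\bar h-\varrho .
\]
By \eqref{E-res} and the choice of $m$, we have $h-\bar h-f\lesssim\epsilon^2$ on $A_{\rho-2\delta}$. The equation $(\partial_\tau+\omega\partial_\theta)\chi=\gamma f$ has the real periodic solution with Fourier coefficients
\[
\chi_0=\gamma\int_0^\tau f_0\,ds,\qquad
\chi_k=\frac{\gamma}{e^{2\pi ik\omega}-1}\int_0^1e^{2\pi ik\omega s}f_k(r,\tau+s)\,ds\quad(k\ne0).
\]
By the definition of $\varrho$, the last integral vanishes at each $r_{kl}$. So $\chi_k$ is holomorphic for $|r|<\rho-\delta$.

Where $\operatorname{dist}(k\omega,\Z)\ge\gamma\delta/10$, the formula gives $\chi_k\lesssim\sup|f_k|$. The other points with $|r|<\rho-2\delta$ lie in disjoint sets $\{|k\omega+l|<\gamma\delta/10\}$, of diameter at most $\delta/4$, and there the same bound follows from the maximum principle. Thus $\chi\lesssim\epsilon$ on $A_{\rho-2\delta}$.

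\smallskip
\emph{The new Hamiltonian.} Let $\phi^s$ be the flow of $\chi$, with $\tau$ frozen. The change of variables $\phi^1$ transforms $\mathcal H$ into $N+\gamma\bar h+\gamma h_+$, where
\[
h_+=h-\bar h-f+\int_0^1\{h-(1-s)f,\chi\}\circ\phi^s\,ds .
\]
By Cauchy's estimates, $h_+\lesssim\epsilon^2$, $\bar h''\lesssim\epsilon$ and $\phi^1-\mathrm{id}\lesssim\epsilon$ on $A_{\rho-4\delta}$. The new time-one map is conjugate to a restriction of the old one, so it has no isolated periodic orbit.

We iterate with $\delta_j=2^{-j}\rho_0/16$ and $\epsilon_j=\epsilon_0^{(3/2)^j}$. If $\epsilon_0$ is small, all the smallness conditions hold, uniformly in $\gamma$, and the changes of variables converge on $A_{\rho_0/2}$. In the limit the Hamiltonian is a function $N_\infty(r)$ with $N_\infty''\ne0$. We take $w=N_\infty'(r)$ and $t=\theta$.
\end{proof}

\begin{corol}\label{C-twist}
Let $F_\eta$, for small $\eta>0$, be real exact symplectic maps, holomorphic on a fixed complex neighborhood of $\T\times\{0\}$, of the form
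\[
F_\eta(\theta,r)=\big(\theta+a+\gamma(1+r)^n/n+O(\gamma\eta),\ r+O(\gamma\eta)\big).
\]
Here $n\ge1$ is fixed, while $a\in\R$ and $\gamma\in(0,1]$ may depend on $\eta$. If $\eta$ is small enough and $F_\eta$ has no isolated periodic orbit, then on some annulus it is analytically conjugate to $(w,t)\mapsto(w,t+w)$.
\end{corol}

\begin{proof}
Let $T_\tau$ be the flow of $N$, where $N'=a+\gamma(1+r)^n/n$. The exact map $T_1^{-1}\circ F_\eta$ is $O(\gamma\eta)$-close to the identity. So it has a generating function $\theta r'+\gamma W(\theta,r')$, with $W=O(\eta)$ periodic in $\theta$. Let $E_\tau$ be generated by $\theta r'+\tau\gamma W$. The isotopy $T_\tau\circ E_\tau$, $0\le\tau\le1$, ends at $F_\eta$. Its Hamiltonian is $N+\gamma h$, with $h=O(\eta)$ on $A_{\rho_0}$, for a small fixed $\rho_0$. We extend it periodically in $\tau$ and apply Proposition~\ref{P-Newton}.
\end{proof}

\subsection{Annuli filled by invariant graphs}

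The next lemma is standard, and we include its short proof.

\begin{lem}\label{L-graphs}
Let $F$ be a measure preserving map of an open annulus, with $\partial\theta'/\partial r>0$. Assume that the annulus is a union of pairwise disjoint invariant Lipschitz graphs. Then some of the graphs have rational rotation number. On a graph with rotation number $d/q$, the angular component $\theta_q$ of $F^q$ satisfies $\theta_q=\theta+d$ and $\partial\theta_q/\partial r>0$. In particular, $F$ has no isolated periodic orbit.
\end{lem}

\begin{proof}
Let $f_\psi(\theta)=\theta'(\theta,\psi(\theta))$ be the lifted circle map on the graph of $\psi$. It depends continuously on $\psi$, and it is strictly increasing in $\psi$. So its rotation number is continuous and takes each irrational value at most once. This proves the first assertion.

Let the rotation number of $f_\psi$ be $d/q$, and choose $\theta_0$ with $f_\psi^q(\theta_0)=\theta_0+d$. Suppose that $f_\psi^q(\theta_1)>\theta_1+d$ for some $\theta_1>\theta_0$. For all the graphs $\tilde\psi$ slightly below $\psi$, the map $f_{\tilde\psi}^q-d$ sends $[\theta_0,\theta_1]$ onto an interval that contains it strictly. This contradicts the invariance of the measure. The opposite inequality is excluded by using the graphs above $\psi$.

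Finally, if $\tilde\psi(\theta)=\psi(\theta)+\delta$, with $\delta>0$ small, then
\[
f_{\tilde\psi}^q(\theta)\ge f_\psi^{q-1}(f_{\tilde\psi}(\theta))\ge f_\psi^q(\theta)+C\delta
\]
for some $C>0$, by the twist condition and because $f_\psi^{-1}$ is Lipschitz.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{T-annulus}]
We may assume that the twist is positive. By Lemma~\ref{L-graphs} and the implicit function theorem, some graph is an analytic circle of fixed points of an iterate $F^q$. We normalize near it as in \cite[Lem.~1]{MRT}. Choose analytic symplectic coordinates $(\theta,I)$ in which the circle is $I=0$. Then
\[
F^q(\theta,I)=\big(\theta+a(\theta)I+O(I^2),\ I+O(I^2)\big),\qquad a>0 .
\]
Taking a new angle proportional to $\int a^{-1/2}d\theta$, with its conjugate action, makes $a$ constant. The preservation of area then forces the second component to be $I+O(I^3)$. With $I=\eta(1+r)$, the map $F^q$ satisfies the hypotheses of Corollary~\ref{C-twist}, for $n=1$ and $\gamma=a\eta$. So $F^q(w,t)=(w,t+w)$ in analytic coordinates on some annulus.

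A circle with $w$ irrational is the closure of an orbit of $F^q$, and so it is one of the $F$-invariant graphs. On it $F$ commutes with an irrational rotation, and hence is a rotation. By continuity, $F(w,t)=(w,t+\beta(w))$ with $q\beta'=1$. We take $\beta$ as a coordinate and apply Theorem~\ref{T-core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-main}]
We use the coordinates \eqref{E-NF}. After a reflection we may assume that $b>0$.

(a)$\Rightarrow$(b). In the variables $\theta=\arg z/2\pi$ and $I=|z|^2$, the map $F$ has positive twist on a punctured neighborhood of $p$. By Birkhoff's theorem, an essential invariant Jordan curve of an area preserving twist map is a Lipschitz graph \cite[Ch.~I]{Her}. The theorem applies here because the restriction of $F$ to a compact annulus extends to a twist map of the cylinder \cite{MF}. Now (b) follows from Lemma~\ref{L-graphs}.

(b)$\Rightarrow$(d). With $z=\eta\sqrt{1+r}\,e^{2\pi i\theta}$, the map takes the form required in Corollary~\ref{C-twist}, with $\gamma=nb\eta^{2n}/2\pi$. By that corollary and Theorem~\ref{T-core}, $F$ is algebraically integrable on an invariant annulus surrounding $p$. This annulus lies in an invariant disc on which all the iterates are analytic. So it defines the same field $K_F$ as the germ at $p$.

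(d)$\Rightarrow$(c) is immediate.

(c)$\Rightarrow$(a). Taking the real or the imaginary part, we may write the first integral as $H=H_1/H_2$, with $H_1,H_2$ coprime real analytic germs. Every non-zero real linear combination $g$ of $H_1$ and $H_2$ satisfies $g\circ F=\text{unit}\cdot g$. We claim that its lowest homogeneous part $g_0$ is a monomial in $z,\bar z$.

This is clear if $\lambda$ is not a root of unity, since $g_0$ is an eigenvector of $z\mapsto\lambda z$. If $\lambda^m=1$, put $\varphi=\arg z$. Then
\[
g\circ F^m-g=mb|z|^{2n}\partial_\varphi g_0+\text{higher order terms},
\]
and so $g_0$ divides $|z|^{2n}\partial_\varphi g_0$. A linear factor of $g_0$ not proportional to $z$ or $\bar z$ would have smaller multiplicity in $\partial_\varphi g_0$. This proves the claim.

Being real, $g_0$ is a multiple of a power of $|z|^2$. After subtracting a constant from $H$, and inverting it if necessary, we obtain $H=C|z|^{2k}(1+O(|z|))$, with $C\ne0$, $k\ge1$, and a remainder that is analytic in polar coordinates. The level sets of $H$ near $p$ are the required curves.
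\end{proof}

\section{Applications}\label{S-appl}

\begin{proof}[Proof of Corollary \ref{C-global}]
By analytic continuation, the field $K_F$ does not change when $F$ is restricted to a smaller invariant domain. This gives (i).

Suppose that there is a transversal homoclinic point. By the Birkhoff--Smale theorem, some compact set contains infinitely many saddle periodic points that have transversal homoclinic points. The indeterminacy points of the first integral $H$ are isolated, so $H$ or $1/H$ is analytic at one of these saddles. It is constant on the unstable manifold, which accumulates on the saddle along infinitely many arcs. Hence $H$ is constant, a contradiction. This proves (ii).

Finally, $\sigma^nK\cdot M_\infty$ has degree $[KM_\infty:M_\infty]$ over $M_\infty$ for every $n$. So $[K\cdot\sigma^nK:K]\le[KM_\infty:K]\,[KM_\infty:M_\infty]$, which is (iii).
\end{proof}

\begin{nota}
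The twist condition cannot be dropped. Consider $F(z)=\lambda z+z^2$ as a real planar map, with $\lambda$ a Diophantine rotation. By Siegel's theorem it is analytically conjugate to a rotation near $0$. So it is measure preserving there, and it satisfies (a) and (b) of Theorem~\ref{T-main}. But $F^{-n}$ has $4^n$ branches, so (d) fails by the last estimate.
\end{nota}

\begin{proof}[Proof of Theorem \ref{T-standard}]
Put $x_n=\sigma^nx$, so that $\sigma^nK=\C(x_n,x_{n+1})$ and $x_{n+1}+x_{n-1}=f(x_n)$. Take a place of $\C(x_0,f(x_0))$ that is ramified over a finite value of $x_0$, and at which $f(x_0)$ is finite. Extend it to a valuation $\nu$ of the algebraic closure of $K_F$ for which the residue $s$ of $x_1$ is transcendental. Let $\bar x_n$ denote the residue of $x_n$, and fix a place $s\to\infty$ of the residue field.

Define $u_0=0$, $u_1=1$ and $u_{n+1}+u_{n-1}=\kappa u_n$. The hypothesis on $\kappa$ says that $u_n\ne0$ for $n\ne0$. By induction in both directions, $x_n$ has a finite residue and $\bar x_n=(u_n+o(1))s$. In particular $\bar x_n$ is transcendental for $n\ne0$, and so $f(x_n)$ is finite and unramified over $\C(x_n)$.

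Let $K_n$ be the strict henselization of $\sigma^nK$ at $\nu$. We have just seen that $K_{n-1}=K_n$ for $n\ne0$. On the other hand, $x_{-1}=f(x_0)-x_1$ is ramified over $K$, so $K_{-1}\ne K_0$.

The center in $\C^2$ of the valuation $\nu\circ\sigma^n$ is the curve $C_n$ with generic point $(\bar x_n,\bar x_{n+1})$. It has the asymptotic direction $(u_n:u_{n+1})$. These directions are pairwise distinct, because $u_{n+1}u_m-u_nu_{m+1}=u_{m-n}$. Hence any fixed curve contains $C_n$ for only finitely many $n$.

Suppose that $F$ is algebraically integrable. Over the complement of a fixed curve of $\C^2$, a model of $KM_\infty$ is \'etale both over the plane and over a model of $M_\infty$. So, for large $|n|$, the field $KM_\infty$ is unramified over both $K$ and $M_\infty$ at $\nu\circ\sigma^n$. Since $\sigma^nM_\infty=M_\infty$, this means that $K_n$ is the strict henselization of $M_\infty$ at $\nu$, for all large $|n|$. Then $K_{-1}=K_0$, a contradiction. The last assertion follows from Theorems~\ref{T-main} and~\ref{T-annulus}.
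\end{proof}

\begin{proof}[Proof of Corollary \ref{C-midpoint}]
With step $h$ and $m_n=(q_n+q_{n+1})/2$, the scheme is
\[
q_{n+1}-q_n=\tfrac h2(p_n+p_{n+1}),\qquad p_{n+1}-p_n=-hV'(m_n).
\]
The variable $x_n=q_n+\frac h2p_n$ satisfies $x_{n-1}=q_n-\frac h2p_n$, and
\[
x_n=m_n+\tfrac{h^2}4V'(m_n),\qquad x_{n+1}+x_{n-1}=4m_n-2x_n .
\]
So, after a linear change of variables, $f(y)=4m(y)-2y$, where $m$ is the inverse of a polynomial of degree at least two. This function is ramified and finite at a critical value of the polynomial, and $f(y)/y\to-2$ on all its branches. Theorem~\ref{T-standard} applies with $\kappa=-2$.
\end{proof}

\end{document}
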